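\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[totalwidth=14.5cm,totalheight=21cm,hmarginratio=1:1]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hit}{\mathrm{Hit}_{n}(S)}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\numberwithin{equation}{section}

\begin{document}

\title[Pressure diameter of the Hitchin component]{The diameter of the Hitchin component in the pressure metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $\mathrm{PSL}(n,\R)$-Hitchin representation of a closed surface group lies at uniformly bounded pressure distance from the Fuchsian locus. The proof follows the length spectrum and the entropy along rays in Fock--Goncharov coordinates, with estimates that are uniform over the whole component. As an application, the Hitchin component has finite diameter whenever $n\geq 3$ and the genus is at least $3$.
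\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction and Main Results}

Let $S$ be a closed oriented surface of genus at least $2$ and let $n\geq 3$. The Hitchin component $\Hit$ of the $\mathrm{PSL}(n,\R)$-character variety contains a copy of Teichm\"uller space, called the Fuchsian locus. Bridgeman, Canary, Labourie and Sambarino (\cite{BCLS}) equipped $\Hit$ with the \emph{pressure metric}. It is invariant under the mapping class group and restricts to a multiple of the Weil--Petersson metric on the Fuchsian locus.

Little is known about this metric far from the Fuchsian locus. Bridgeman, Canary and Sambarino asked whether that locus is coarsely dense (\cite[Problem 6(a)]{BCS}). Later, Blayac, Hamenst\"adt, Marty and Monti (\cite{BHMM}) proved that grafting paths through a Fuchsian representation have finite length. They also showed that, in genus at least $3$, certain subsets of infinite Weil--Petersson diameter are bounded for the pressure distance. They then asked whether the diameter of $\Hit$ is finite. We answer the first question in every genus, and the second in genus at least $3$.

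\begin{bigthm}\label{thmA}
There is a constant $C=C(S,n)$ such that every point of $\Hit$ is at pressure distance at most $C$ from the Fuchsian locus. The quotient of $\Hit$ by the mapping class group has finite diameter.
\end{bigthm}

\begin{bigthm}\label{thmB}
If $S$ has genus at least $3$, then $\Hit$ has finite diameter for the pressure metric.
\end{bigthm}

Both theorems hold for the original metric of \cite{BCLS}, defined by the spectral radius, and for the one defined by the Hilbert length. We do not treat the other Finsler lengths used in \cite{BHMM}. In genus $2$, Theorem \ref{thmA} reduces the question about the diameter to the Fuchsian locus, but we do not settle it here.\\

The guiding idea comes from the work of Ouyang and Tamburelli on the $\mathrm{SO}_{0}(2,3)$-Hitchin component (\cite{OT}). They compare a high energy length spectrum with that of a flat metric, which is exactly homogeneous along a ray of quartic differentials. They do so one subsurface at a time by means of geodesic currents, and the same comparison governs the entropy along the ray. Now, the pressure metric does not see a rescaling of the length spectrum. Such a ray should therefore be short, however large the energy at which it starts. We carry this out in every rank, replacing rays of differentials by rays in the coordinates of Fock--Goncharov (\cite{FG}) and Bonahon--Dreyer (\cite{BD}).

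\begin{bigthm}\label{thmC}
For every $\rho\in\Hit$ there are a pants decomposition $P$ and a smooth path $(\rho_{s})_{0<s\leq1}$ of pressure length at most $C(S,n)$ with the following properties: $\rho_{1}=\rho$, the representation $\rho_{s}$ is Fuchsian for small $s$, and all curves of $P$ are pinched as $s\to0$.
\end{bigthm}

As in \cite{BHMM}, we express the speed of a path through the second variations of the lengths and of the entropy. Along a ray, the first of these is controlled by the variance of a Markov chain, which we bound using geodesic currents. Away from boundedly many scales, the entropy is nearly proportional to $1/s$, or close to the entropy of a cusp, or close to its maximum. These facts make the lengths of the dyadic pieces of the ray summable. Our coding of closed geodesics and our lower bounds for their lengths are close to those of Zhang (\cite{Zhang}) and Martone--Zhang (\cite{MZ}).

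To deduce Theorem \ref{thmB}, we change the pants decomposition while the entropy is carried by a disjoint subsurface. This shortcut is due to \cite{BHMM}, and Aougab, Clay and Rieck (\cite{ACR}) found a similar one in outer space.

\section{Background}

We write $f\lesssim g$ if $f\leq Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Unless stated otherwise, the constants $c,C>0$ depend only on $S$ and $n$.

\subsection{The pressure metric}
For $\eta\in\pi_{1}(S)$, let $\omega(\eta)$ be the logarithm of the spectral radius of $\rho(\eta)$, and let $\ell(\eta)=\omega(\eta)+\omega(\eta^{-1})$ be the Hilbert length. We fix $\mathsf a\in[0,1]$ and set
\[
\varphi(\eta)=\mathsf a\,\omega(\eta)+(1-\mathsf a)\,\omega(\eta^{-1}).
\]
Then $\varphi\asymp\omega\asymp\ell$. Let $\mathcal R_{T}$ be the set of oriented closed geodesics with $\varphi\leq T$, and let $h$ be the exponential growth rate of $\#\mathcal R_{T}$. We put $u=1/h$ and $H=(n-1)h$. Potrie and Sambarino proved that $H\leq2$ (\cite[Corollary 1.4]{PS}). For a function $f$ on closed geodesics, we write
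\[
\av{f}=\limsup_{T\to\infty}\frac{1}{\#\mathcal R_{T}}\sum_{\eta\in\mathcal R_{T}}\frac{f(\eta)}{\varphi(\eta)} .
\]
The pressure form at $\rho$ is the Hessian of $\rho'\mapsto h(\rho')\av{\varphi_{\rho'}}/h(\rho)$ at its minimum $\rho'=\rho$ (\cite{BCLS}). We denote the associated path distance by $\dist$. Lengths are periods of an analytic family of H\"older functions, so derivatives commute with $\av{\cdot}$. Along a smooth path we obtain
\begin{equation}\label{eq:speed}
\frac{u'}{u}=\av{\varphi'},\qquad \|\rho'\|^{2}=\av{\varphi''}-\frac{u''}{u}.
\end{equation}

\begin{lemma}\label{lm:interval}
Let $\epsilon\leq1$, and suppose that $s|u'|\lesssim u$ and $s^{2}\av{\varphi''}\lesssim\epsilon$ on $[\sigma,2\sigma]$. The path has length $\lesssim\sqrt{\epsilon}$ on this interval in each of the following cases:
\begin{enumerate}[i)]
\item $su'/u=O(\epsilon)$ on $[\sigma,2\sigma]$, or $su'/u=1+O(\epsilon)$ on $[\sigma,2\sigma]$;
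\item the hypotheses hold on $[\sigma/2,4\sigma]$, and there $u=u_{0}(1+O(\epsilon))$ for a constant $u_{0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $u$ varies by a bounded factor. By \eqref{eq:speed} and the Cauchy--Schwarz inequality, it suffices to show that $|u'(2\sigma)-u'(\sigma)|\lesssim\epsilon u/\sigma$. This is immediate in case i). In case ii), equation \eqref{eq:speed} gives $u''\lesssim\epsilon u/\sigma^{2}$. Hence $u(s\pm\sigma/2)\leq u(s)\pm\sigma u'(s)/2+C\epsilon u$, and so $\sigma|u'(s)|\lesssim\epsilon u$.
\end{proof}

\begin{lemma}\label{lm:count}
If $\sum_{\eta}e^{-h'f(\eta)}<\infty$ for all $h'>h_{0}$, then $\av{\varphi-f}\leq1-h/h_{0}$.
\end{lemma}
\begin{proof}
The function $f$ is bounded below, and at most $O(e^{h'tT})$ geodesics have $f\leq tT$. For $t<h/h_{0}$, these form a vanishing proportion of $\mathcal R_{T}$.
\end{proof}

\subsection{Geodesic currents}
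A Hitchin representation has a positive equivariant flag curve $\xi$ (\cite{Lab}, \cite{FG}). For $p\in\partial\pi_{1}(S)$, let $\xi^{1}(p)$ and $\xi^{*}(p)$ be a unit vector and a unit covector representing the line and the hyperplane of $\xi(p)$. Put $(p,q)=|\xi^{*}(p)(\xi^{1}(q))|$. A \emph{box} $I\times J$ is the set of geodesics joining two disjoint closed arcs $I=[p,p']$ and $J=[q,q']$. The two cross ratios
\[
\log\frac{(p,q)(p',q')}{(p,q')(p',q)}\qquad\text{and}\qquad\log\frac{(q,p)(q',p')}{(q',p)(q,p')}
\]
are positive. Their mean is $\mu(I\times J)$ for a geodesic current $\mu$ with $i(\mu,\eta)=\ell(\eta)$ (\cite{MZ}).

Fix an auxiliary hyperbolic metric. The current $\mu$ defines an invariant pseudo-distance on $\widetilde S$ which is additive along geodesics. The minimal displacement of $\eta$ is $\ell(\eta)$, and it is attained on the axis (\cite[Section 4]{BIPP}). We can thus speak of the $\mu$-length of a piecewise geodesic graph. We also use the collar lemma of \cite{LZ}: if $i(\eta,\eta')\neq0$, then $(e^{\ell(\eta)}-1)(e^{\ell(\eta')}-1)>1$.

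The Bowen--Margulis current $m$ assigns to a box the value of $\av{\cdot}$ on the number of lifts of $\eta$ going from $I$ to $J$. By \cite{Sam}, it has the form
\[
dm=[p,q]^{-h}\,d\nu^{-}(p)\,d\nu^{+}(q),\qquad [p,q]=(p,q)^{\mathsf a}(q,p)^{1-\mathsf a}.
\]
Here $\nu^{\pm}$ have no atoms, and $d\nu^{+}(gq)=e^{-hc(g,q)}d\nu^{+}(q)$ for the cocycle $c(g,q)=\mathsf a\log\|\rho(g)\xi^{1}(q)\|+(1-\mathsf a)\log\|\rho(g)\xi^{*}(q)\|$. The same holds for $\nu^{-}$ with $\mathsf a$ and $1-\mathsf a$ exchanged.

\begin{lemma}\label{lm:gibbs}
If $g\neq1$, $g^{-1}I\subset I$ and $gJ\subset J$, then
\[
m(I\times gJ)\leq e^{-h(\varphi(g)-4\mu(I\times J))}\,m(I\times J).
\]
\end{lemma}
\begin{proof}
The substitution $q\mapsto gq$ multiplies the density of $m$ by $e^{-hf}$, where $f=c(g,q)+\log[p,gq]-\log[p,q]$. The fixed points $g^{-}\in I$ and $g^{+}\in J$ give eigenvectors of $\rho(g)$, so that
\[
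f-\varphi(g)=\log\frac{[p,gq][g^{-},g^{+}]}{[p,g^{+}][g^{-},gq]}-\log\frac{[p,q][g^{-},g^{+}]}{[p,g^{+}][g^{-},q]} .
\]
Each term is at most $2\mu(I\times J)$ in absolute value.
\end{proof}

\section{The length spectrum in coordinates}

\subsection{Coordinates}
We recall what we need from \cite[Section 9]{FG} and \cite{BD}; see also \cite{Zhang}. Let $P$ be an oriented pants decomposition. Cut each pair of pants $Y$ into two ideal triangles, by three leaves joining its boundary components in pairs. We let the leaves spiral onto each $\gamma\in P$ in the positive direction from both sides. There are finitely many such laminations up to mapping classes. Let $x_{Y}$ be the vector of triangle invariants and of shears along the three leaves in $Y$. A \emph{monomial} is the exponential of a linear form in these invariants, taken from a fixed finite list.

Each isolated leaf of $\widetilde S$ carries a basis of $\R^{n}$ adapted to the flags at its endpoints. Suppose that two sides of a triangle meet at $p$, and order their bases along $\xi(p)$. After a choice of signs, the change of basis is an upper triangular, totally nonnegative matrix of determinant one. Its diagonal entries are monomials, and each entry above the diagonal is a nonempty sum of boundedly many monomials. We call it a \emph{triangle matrix}. At $x_{Y}=0$, these matrices are the symmetric powers of those of the thrice-punctured sphere.

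Let $\lambda=(\lambda_{1}>\dots>\lambda_{n})$ be the logarithms of the eigenvalues of $\rho(\gamma)$. We write
\[
\alpha_{i}=\lambda_{i}-\lambda_{i+1},\qquad\alpha_{ij}=|\lambda_{i}-\lambda_{j}|,\qquad L=\ell(\gamma),\qquad\ex=\max_{i}\log^{+}\frac{L}{(1+L)\alpha_{i}},
\]
and add a subscript $\gamma$ when needed. The $3(n-1)$ numbers $\alpha_{i}$ of the boundary of $Y$ are independent linear forms in $x_{Y}$. The vector $x=(x_{Y})$ ranges over the cone where these forms are positive and agree on the two sides of each $\gamma$.

Let $p$ be the attracting endpoint of a lift of $\gamma$. On each side of the lift, the leaves ending at $p$ form a fan, which $\gamma$ shifts by two triangles. Choose a base leaf in each fan. The product $T$ of the two triangle matrices leading from it towards the lift has diagonal $e^{-\lambda}$. Thus $T=Ue^{-\lambda}U^{-1}$, where $U$ is the unipotent matrix
\begin{equation}\label{eq:U}
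U_{at}=\sum_{a=i_{0}<\dots<i_{r}=t}\ \prod_{l=1}^{r}\frac{e^{\lambda_{t}}\,T_{i_{l-1}i_{l}}}{1-e^{-\alpha_{i_{l-1}t}}}.
\end{equation}
Each side of $\gamma$ yields in this way an eigenbasis of $\rho(\gamma)$. By positivity of $\xi$, the two differ by a positive diagonal matrix $e^{d_{\gamma}}$, where the entries of $d_{\gamma}$ sum to zero. Bending along $\gamma$ translates $d_{\gamma}$, just as it translates the closed leaf shears of \cite{BD}. Hence $(x,d)$ are smooth global coordinates on $\Hit$, with $d$ unconstrained. Moving a base leaf by $\gamma$ changes $d_{\gamma}$ by $\pm\lambda$.

We choose vectors $v_{\gamma,i}$ dual to the forms $\alpha_{\gamma,i}$ and supported on the pants adjacent to $\gamma$. The coordinates of a Fuchsian pair of pants are linear in its boundary lengths. So we can arrange, setting $v_{\gamma}=\sum_{i}v_{\gamma,i}$, that $(\sum l_{\gamma}v_{\gamma},0)$ is Fuchsian with hyperbolic lengths $l_{\gamma}$.

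\subsection{Runs}
From now on we discard the multiples of the curves of $P$, which affect neither $h$ nor $\av{\cdot}$. A lift of any other closed geodesic $\eta$ splits into \emph{runs}. These are the maximal segments, going from one leaf to another, along which all the leaves crossed have a common endpoint. The $j$-th run goes from an isolated leaf $e_{j}$ to $e_{j+1}$, and we call these the \emph{turning leaves}. Let $|\eta|$ be the number of runs in one period and $n_{Y}(\eta)$ the number of turning leaves in $Y$. Sums over $j$ are taken over one period.

At $e_{j}$, the geodesic crosses two opposite sides of the quadrilateral with diagonal $e_{j}$. These sides cut off a box $I_{j}\times J_{j}$. Up to $\pi_{1}(S)$, there are boundedly many such \emph{turning boxes}.

The common endpoint of a run belongs to a lift of some $\gamma\in P$, and we say that the run is \emph{at} $\gamma$. It is a \emph{crossing} if it crosses this lift and an \emph{excursion} otherwise. Its change of basis is
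\[
M=QUe^{\kappa}U'Q',\quad\kappa=\pm(k\lambda+d_{\gamma}),\qquad\text{or}\qquad M=T^{k}Q,\quad\kappa=\pm k\lambda,
\]
respectively. Here $k\in\mathbb Z$ for a crossing and $k\geq0$ for an excursion. The matrices $Q,Q'$ are triangle matrices or the identity, $U'$ has the same form as \eqref{eq:U}, and $T^{k}$ is a power of a product of two triangle matrices, with diagonal $e^{\kappa}$. Up to $\pi_{1}(S)$, a run is determined by $k$ and boundedly many choices. Changing the integers $k$ produces the sequence of runs of another closed geodesic.

Let $\Pi$ be the permutation matrix that reverses a basis. Then $\rho(\eta)$ is conjugate to the positive matrix $M_{1}\Pi\cdots M_{|\eta|}\Pi$. The runs of $\eta^{-1}$ are those of $\eta$ reversed, so our estimates for $\omega$ will also hold for $\varphi$.

Expanding the products, each entry of $M$ is a sum of boundedly many \emph{terms}
\begin{equation}\label{eq:term}
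e^{F}=(\text{monomial})\cdot e^{\kappa_{t}}Z,\qquad Z=\sum_{k_{i}\geq0,\ \sum k_{i}\leq\bar k}\exp\Big(-\sum_{i\in\I\setminus\{t\}}k_{i}\alpha_{it}\Big),
\end{equation}
where $t\in\I\subset\{1,\dots,n\}$. For a crossing, $\bar k=\infty$. For an excursion, $\bar k=k+1-|\I|$ and $t$ maximizes $\kappa$ on $\I$. We call $e^{\kappa_{t}}Z$ the \emph{core} of the term. Note that
\begin{equation}\label{eq:Z}
Z\asymp\prod_{i\in\I\setminus\{t\}}\big(1+\min(\bar k,1/\alpha_{it})\big).
\end{equation}
The \emph{depth} of the run is $A=\log(1+1/L)$ for a crossing and $A=\log(1+\min(k,1/L))$ for an excursion. We set $\ex=0$ for an excursion.

A term is \emph{full} if $|\I|=n$, and a run is \emph{long} if it is a crossing or $k\geq n$. The corner entry $M_{1n}$ of a long run contains full terms, and for a crossing every $t$ occurs among them. If $K$ is the largest value of $1+|x_{Y}|$ over the pants met by the run, then
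\begin{equation}\label{eq:corner}
\omega(\eta)\geq\sum_{j}\log(M_{j})_{1n},\qquad\log M_{1n}\geq(n-1)A+c\,(|\kappa|+\ex)-CK .
\end{equation}
The first inequality holds because $(M\Pi)_{11}=M_{1n}$. For the second we use \eqref{eq:Z} twice: choosing $t$ with $\kappa_{t}$ maximal gives the term $|\kappa|$, and averaging over $t$ gives the term $\ex$. For a run that is not long, the inequality is trivial.

\subsection{Short curves}
Suppose that $L_{\gamma}\leq n$. In each fan at $\gamma$, rescale the bases equivariantly by diagonal matrices of determinant one, so that $T_{i,i+1}=1$ and the first triangle matrix has unit diagonal. We call these bases \emph{balanced}. Total nonnegativity gives $T_{ac}T_{bb}\leq T_{ab}T_{bc}$ for $a<b<c$. Hence $T$ and both triangle matrices have bounded entries and diagonals $\asymp1$. The rescaling replaces $d_{\gamma}$ by $\tilde d_{\gamma}=d_{\gamma}+O(K)$, and $\kappa$ by the corresponding $\tilde\kappa$. We put
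\[
\Psi=(n-1)A+c\,(|\tilde\kappa|+\ex).
\]

\begin{lemma}\label{lm:cusp}
Let $M$ be the matrix of a long run at $\gamma$, in balanced bases. Let $f$ be a row of the product of the preceding runs and $y$ a column of the product of the following ones, written in the same bases.
\begin{enumerate}[i)]
\item $M_{1n}$ is comparable to the sum of the full cores, and $\log M_{1n}\geq\Psi-C$.
\item $fMy\asymp f(1)M_{1n}y(n)$, and the terms that are not full contribute a fraction $\lesssim e^{-A}$ of $fMy$.
\end{enumerate}
\end{lemma}
\begin{proof}
In balanced bases every core has a bounded coefficient, and the full cores have coefficients $\asymp1$. This gives i), as in \eqref{eq:corner}. By \eqref{eq:Z}, adding an index to $\I$ multiplies the core by at least $ce^{A}$. Indeed, if the new index $t'$ takes the place of $t$ in an excursion, the gain $e^{k\alpha_{tt'}}$ outweighs the loss $(1+k\alpha_{tt'})^{n}$.

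It remains to show that $f(a)\lesssim f(1)$ and $y(b)\lesssim y(n)$. By symmetry we only consider $f$. Let $p$ be the endpoint of the run and $pq$ its first leaf. Let $Q$ be the matrix of the preceding triangle $pqz$, which is entered through $qz$. Then $f$ is a nonnegative combination of the rows of $Q\Pi$. By total nonnegativity, the ratio of the $a$-th entry to the first is largest in the first row, which represents $\xi^{*}(z)$. But $\xi^{*}(z)$ is also represented by the first row of the triangle matrix from $pz$ to $pq$. That matrix belongs to the fan at $p$, so the ratios are bounded.
\end{proof}

We use this to open short curves. Let $\mathcal C\subset P$ consist of curves with $L\leq1$. Let $0<\beta\leq1$ and $k_{0}\geq n$. Call a run \emph{deep} if it is at a curve of $\mathcal C$ and is either a crossing or has $k\geq k_{0}$. Let $\hat\eta$ be obtained from $\eta$ by setting $k=n$ in all deep runs. Let $\hat\rho$ have coordinates $\hat x=x+\beta\sum_{\gamma\in\mathcal C}v_{\gamma}$, with $\tilde d=0$ on $\mathcal C$ and $d$ unchanged elsewhere.

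\begin{lemma}\label{lm:surgery}
Put $\hat\Psi=(n-1)\log(1/\beta)$ for crossings and $\hat\Psi=0$ for excursions. Then
\[
\varphi_{\rho}(\eta)\geq\varphi_{\hat\rho}(\hat\eta)+\sum_{j\ \mathrm{deep}}(\Psi_{j}-\hat\Psi_{j}-C)-Ck_{0}\beta|\eta| .
\]
In particular, $\varphi_{\rho}(\eta)\geq\sum_{j}((n-1)A_{j}-C)$.
\end{lemma}
\begin{proof}
Compute both spectral radii from traces of high powers. In both products, replace the matrices of the deep runs, one after another, by their corner entries alone. By Lemma \ref{lm:cusp}, each replacement changes the trace by a bounded factor. The inequalities $f(a)\lesssim f(1)$ and $y(b)\lesssim y(n)$ clearly survive the earlier replacements.

The rescalings to balanced bases for $\rho$ and $\hat\rho$ differ by bounded factors. The balanced corner entry is $\gtrsim e^{\Psi}$ for $\rho$ and $\lesssim e^{\hat\Psi}$ for $\hat\rho$. In the other runs at $\mathcal C$, the entries change by a factor $e^{O(\beta)}$ per triangle. In runs at the remaining curves, only the monomials change. For the last claim, take $\mathcal C=\{\gamma: L_{\gamma}\leq1\}$, $\beta=1$ and $k_{0}=n$.
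\end{proof}

\subsection{Adapted pants decompositions}
Fix a figure-eight geodesic $E_{Y}$ in each $Y$. The matrix description gives $\ell(E_{Y})\lesssim1+|x_{Y}|$.

\begin{lemma}\label{lm:crossing}
Suppose that $\ell(E_{Y})\leq C_{1}K$ and that every closed geodesic crossing $E_{Y}$ has $\ell\geq K$. Then $\ell(\eta)\geq c(C_{1})\,K\,n_{Y}(\eta)$ for all $\eta$.
\end{lemma}
\begin{proof}
Since $E_{Y}$ fills $Y$, every geodesic in a turning box of $Y$ crosses a lift of $E_{Y}$. By compactness finitely many lifts suffice, so $n_{Y}(\eta)\lesssim i:=i(\eta,E_{Y})$. Moreover, there is a bound $q$ such that among any $q$ lifts of $E_{Y}$ two are disjoint.

At least half of the crossings of $\eta$ with $E_{Y}$ have the same sign. Given $N\geq q$, we can thus find $N$ such crossings on a segment of the axis of $\mu$-length at most $2N\ell(\eta)/i$. Among them, $q$ project to an arc of $E_{Y}$ of $\mu$-length at most $2qC_{1}K/N$. Two of these lie on disjoint lifts. Let $g$ be the deck transformation represented by the loop made of the corresponding arcs of $\eta$ and $E_{Y}$. It maps a half-plane bounded by the first lift strictly into itself, so its axis crosses $E_{Y}$. Therefore
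\[
K\leq\ell(g)\leq2N\ell(\eta)/i+2qC_{1}K/N ,
\]
and we conclude by taking $N\geq4qC_{1}$.
\end{proof}

\begin{lemma}\label{lm:adapted}
There is a constant $C_{0}$ such that every $\rho$ admits a pants decomposition with the following property: for all $Y$, every closed geodesic crossing $E_{Y}$ has $\ell\geq(1+|x_{Y}|)/C_{0}$.
\end{lemma}
\begin{proof}
We start with a topological remark. Let $\Sigma$ be a subsurface with geodesic boundary. Let $G\subset\Sigma$ be a connected graph of $\mu$-length $|G|$ that cannot be homotoped into a point or a boundary component. Add the complementary discs to a regular neighborhood of $G$. If the result has a boundary component that is not peripheral in $\Sigma$, this curve has length at most $2|G|$. Otherwise $G$ contains a spine of $\Sigma$ (of $\Sigma$ minus a disc, if $\Sigma=S$), and spines have finitely many topological types. So $\Sigma$ contains a non-peripheral simple closed curve of length $\lesssim|G|$, unless it is a pair of pants. In that case its boundary curves and $E_{\Sigma}$ have length $\lesssim|G|$.

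Choose $\gamma_{i}$ inductively as a shortest simple closed geodesic disjoint from $\gamma_{1},\dots,\gamma_{i-1}$. We claim that $\ell(\eta)\gtrsim\ell(\gamma_{i})$ if $\eta$ crosses $\gamma_{i}$. Let $\Sigma$ be the component containing $\gamma_{i}$ of the complement of the previous curves. Let $G$ be a component of $\eta\cap\Sigma$, together with the boundary curves on which it ends, if any. By induction $|G|\lesssim\ell(\eta)$, so the claim follows from the remark. The same argument with $\Sigma=Y$ gives $\ell(\eta)\gtrsim\ell(E_{Y})$ if $\eta$ crosses $E_{Y}$.

It remains to prove that $\ell(E_{Y})\gtrsim1+|x_{Y}|$. By the collar lemma, $\ell(E_{Y})\gtrsim1$. Traces are finite sums of monomials and eigenvalues are positive, so $\ell(E_{Y})=f(x_{Y})+O(1)$, where $f$ is a maximum of finitely many linear forms. It suffices to show that $f$ does not vanish at any $z\neq0$ in the closed cone $\{\alpha\geq0\}$.

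Suppose that $f(z)=0$. Then $\ell(E_{Y})$ is bounded along $x_{Y}+rz$ as $r\to\infty$. By the remark, so are the boundary lengths, and thus the boundary eigenvalues are constant. Glue to $Y$ a second pair of pants with the same boundary eigenvalues and diverging coordinates. We obtain an internal sequence in genus $2$, in the sense of \cite{Zhang}. By \cite[Theorem 1.1]{Zhang}, along such a sequence every curve that is not a multiple of a pants curve has length tending to infinity. This is a contradiction.
\end{proof}

We call such a decomposition \emph{adapted} to $\rho$. By the collar lemma, we can enlarge $C_{0}$ so that $P$ is adapted whenever all $|x_{Y}|\leq1$.

\section{The length spectrum along rays}

\subsection{The ray}
Let $P$ be adapted to $\rho=(x,d)$. We choose the base leaves so that $|d_{\gamma}|$ is minimal, which gives $|k\lambda+d_{\gamma}|\gtrsim|k|L+|d_{\gamma}|$ for all $k\in\mathbb Z$.

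Our path is a small perturbation of $(sx,sd)$. The perturbation is needed because a very small gap $\alpha_{i}$ contributes $\log(1/\alpha_{i})$ to the length of a crossing, and this quantity must be rescaled too. For $\gamma\in P$ adjacent to $Y$ and $Y'$, let $B=|x_{Y}|+|x_{Y'}|+|d_{\gamma}|+\ex_{\gamma}$ and
\[
W(s)=1+sB,\qquad R(s)=R_{0}W(s)^{1/8},\qquad\varepsilon(s)=\frac{sL}{1+sL},
\]
where the large constant $R_{0}$ is fixed in Proposition \ref{prop:lower}. Put $s_{*}=1/(1+\max_{\gamma}B)$ and $\tau(s)=s\chi(s/s_{*})$. Here $\chi$ is a fixed smooth function with values in $[0,1]$, equal to $0$ on $(0,1/2]$ and to $1$ on $[1,\infty)$. We define
\[
a_{i}=\log^{+}\frac{\varepsilon(1)e^{-R(1)}}{\alpha_{i}},\qquad\delta_{i}(s)=\varepsilon(s)e^{-\tau(s)a_{i}-R(s)},\qquad\bar x=x-\sum_{\gamma,i}\delta_{\gamma,i}(1)v_{\gamma,i}.
\]
Note that $\alpha_{i}(\bar x)\geq0$, with equality if $a_{i}>0$. The \emph{ray} $\rho_{s}$, $0<s\leq1$, has coordinates
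\[
x(s)=\tau(s)\bar x+\sum_{\gamma,i}\delta_{\gamma,i}(s)v_{\gamma,i},\qquad d(s)=\tau(s)d .
\]
We have $\rho_{1}=\rho$. For $s\leq s_{*}/2$ the representation $\rho_{s}$ is Fuchsian, and the curves of $P$ are pinched as $s\to0$.

In this section and the next, $x$, $d$ and $L$ refer to $\rho$, while all other quantities refer to $\rho_{s}$. We have $\ell(\gamma)\asymp sL$. For $s\leq s_{*}$ we have $W\leq2$ and $\delta_{i}\asymp sL$. Using this on $(0,s_{*}]$ and $\tau=s$ elsewhere, we find, with the notation $\D f=f-sf'$,
\begin{gather}
|x_{Y}(s)|+s|x_{Y}'(s)|+s^{2}|x_{Y}''(s)|\lesssim s|x_{Y}|,\label{eq:xder}\\
|\D\alpha_{i}|+s^{2}|\alpha_{i}''|\lesssim W^{2}\delta_{i},\qquad\varepsilon e^{-CW}\leq\delta_{i}\leq\min(\alpha_{i},\varepsilon e^{-R}).\label{eq:ader}
\end{gather}
Let $K_{Y}=1+s|x_{Y}|$, and let $K_{j}$ be its largest value over the pants met by the $j$-th run. The \emph{weight} of this run is
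\[
w_{j}=K_{j}+k\,sL\quad\text{for an excursion},\qquad w_{j}=W+|k|\,sL\quad\text{for a crossing}.
\]

\begin{prop}\label{prop:lower}
For all $s\in(0,1]$ and all $\eta$, we have $\varphi(\eta)\gtrsim\sum_{j}(w_{j}+A_{j})$.
\end{prop}
\begin{proof}
At $s=1$, Lemma \ref{lm:crossing} gives $\sum K_{j}\lesssim\omega_{\rho}(\eta)$. Then \eqref{eq:corner} gives $\sum|k_{j}|L_{j}\lesssim\omega_{\rho}(\eta)$, where $L_{j}$ is the value of $L$ for the $j$-th run.

Let $s\geq s_{*}$. Since $R$ is concave, $\delta_{i}(s)\leq\delta_{i}(1)^{s}$. Thus $\alpha_{it}(s)\lesssim\alpha_{it}(1)^{s}$ whenever $\alpha_{it}(1)\leq1$, and so $Z(s)\gtrsim Z(1)^{s}$ by \eqref{eq:Z}. Moreover, $x(s)=sx+O(1)$ and $\lambda(s)=s\lambda(1)+O(e^{-R_{0}}sL)$. Every term therefore satisfies
\[
F(s)\geq sF(1)-C-Ce^{-R_{0}}s|k|L ,
\]
with $C$ independent of $R_{0}$. Recall that $\sum z_{i}^{s}\geq(\sum z_{i})^{s}$ for $s\leq1$. Fixing $R_{0}$ large, we obtain
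\[
\omega(\eta)\geq\frac{s}{2}\,\omega_{\rho}(\eta)-C|\eta|\geq\sum_{Y}(cK_{Y}-C)\,n_{Y}(\eta).
\]
If $K_{Y}\leq2C/c$, the collar lemma and Lemma \ref{lm:crossing}, applied to $\rho_{s}$, give $n_{Y}(\eta)\lesssim\omega(\eta)$. Hence $\sum K_{j}\lesssim\omega(\eta)$. For $s\leq s_{*}$ all $K_{Y}$ are bounded, and the collar lemma alone gives the same conclusion.

Finally, we claim that $w_{j}\lesssim K_{j}+|\kappa|+\ex$. The choice of base leaves gives $s(|k|L+|d_{\gamma}|)\lesssim1+|\kappa|$ for a crossing. Also $\ex(1)\leq\max a_{i}+R(1)\leq\max a_{i}+B/2+C$, while $\tau a_{i}\leq\ex(s)+C$. The claim follows, and \eqref{eq:corner} completes the proof.
\end{proof}

\subsection{Variation of lengths}
Fix $\eta$. Let $y_{j}$ be the positive vector of coordinates of $\xi^{1}(\eta^{+})$ at $e_{j}$, so that $y_{j}=M_{j}\Pi y_{j+1}$. Let $f_{j}$ be the positive row of coordinates of $\xi^{*}(\eta^{-})$. A term $e^{F}$ in the entry $(a,b)$ of $M_{j}\Pi$ is given the transition probability
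\[
\pi_{j}=e^{F}y_{j+1}(b)/y_{j}(a).
\]
This defines a Markov chain, periodic in $j$, whose state at $e_{j}$ has law proportional to $f_{j}(a)y_{j}(a)$. We denote by $F_{j}$ the logarithm of the random term chosen in the $j$-th run. The usual formulas for a Perron eigenvalue read
\begin{equation}\label{eq:perron}
\begin{gathered}
\omega=\sum_{j}\E(F_{j}-\log\pi_{j}),\qquad\omega'=\sum_{j}\E F_{j}',\\
\omega''=\sum_{j}\E F_{j}''+\sum_{j}\sum_{i\in\mathbb Z}\Cov(F_{i}',F_{j}').
\end{gathered}
\end{equation}
If $e_{j}$ lies in $Y$, the two triangle matrices adjacent to it show that
\begin{equation}\label{eq:dominate}
f_{j}(a)\leq e^{CK_{Y}}f_{j}(1),\qquad y_{j}(a)\leq e^{CK_{Y}}y_{j}(1).
\end{equation}
The next lemma says that, apart from its depth, each run is almost homogeneous in $s$. We set $\mathcal E_{j}=w_{j}^{1/4}+w_{j}/K_{j}$.

\begin{lemma}\label{lm:terms}
We have $\E|s^{2}F_{j}''|\lesssim\mathcal E_{j}$, $\ \E|\D F_{j}|\lesssim A_{j}+\mathcal E_{j}$ and $\Var(\D F_{j})\lesssim w_{j}^{1/4}$.
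\end{lemma}
\begin{proof}
We drop the index $j$ and examine each factor of \eqref{eq:term}. Since $|k|\varepsilon\leq w$,
\begin{equation}\label{eq:small}
W^{4}\min(1,|k|\varepsilon e^{-R})\leq W^{4}e^{-R/8}w^{1/8}\lesssim w^{1/8}.
\end{equation}
The monomial contributes $O(1)$ to both $\D F$ and $s^{2}F''$.\\

\underline{\textit{The factor $e^{\kappa_{t}}$.}} By \eqref{eq:ader}, we have $|\D\kappa_{t}|+s^{2}|\kappa_{t}''|\lesssim1+|k|W^{2}\varepsilon e^{-R}\lesssim w/K$. Let $t_{0}$ maximize $\kappa$. Again by \eqref{eq:ader},
\[
|\D\kappa_{t}-\D\kappa_{t_{0}}|\lesssim1+W^{2}\min(|k|\alpha_{tt_{0}},|k|\varepsilon e^{-R}).
\]
In a long run, each factor in \eqref{eq:Z} lies between $ce^{A}$ and $e^{A+CW}$. Compare a term of index $t$ with a full term of index $t_{0}$, using \eqref{eq:dominate}. Its probability is at most $\exp(CW-|k|\alpha_{tt_{0}})$. Hence $|k|\alpha_{tt_{0}}$ has $L^{2}$-norm $\lesssim W$, which is also obvious if the run is not long. By \eqref{eq:small}, $\Var(\D\kappa_{t})\lesssim w^{1/4}$.\\

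\underline{\textit{The factor $Z$.}} We claim that
\begin{equation}\label{eq:claimZ}
\D\log Z=(|\I|-1)A+O(w^{1/8}),\qquad s^{2}(\log Z)''=O(w^{1/4}).
\end{equation}
For an excursion, \eqref{eq:Z} gives $\log Z=(|\I|-1)A+O(\log(2+w))$. Regard $\zeta=\sum k_{i}\alpha_{it}$ as a random variable with law $e^{-\zeta}/Z$. Halving all the $\alpha_{it}$ changes $Z$ by a bounded factor, so $\zeta$ has bounded moments. By \eqref{eq:ader},
\[
s|\zeta'|+s^{2}|\zeta''|\lesssim\zeta+W^{2}\min(\zeta,k\varepsilon e^{-R}).
\]
Since $(\log Z)'=-\E\zeta'$ and $(\log Z)''=\Var(\zeta')-\E\zeta''$, the claim follows from \eqref{eq:small}.

For a crossing, $Z$ is a product of factors $(1-e^{-\alpha})^{-1}$ with $\alpha=\alpha_{it}$. If $s\leq s_{*}$, then $\alpha\asymp\varepsilon$ and the claim follows from \eqref{eq:ader}. Assume $s\geq s_{*}$. Call $f$ \emph{tame} if $|\D f|\lesssim R$ and $s^{2}|f''|\lesssim R^{2}$.

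Each $f_{i}=\log(\alpha_{i}/\varepsilon)$ is tame. Indeed, if $a_{i}>0$, then $f_{i}=-sa_{i}-R$. If $a_{i}=0$, then $e^{f_{i}}=\alpha_{i}(\bar x)(1+sL)/L+e^{-R}$, so that $|f_{i}|+s|f_{i}'|\lesssim R$ and $s^{2}|f_{i}''|\lesssim R^{2}$. Next, write $f=\log(\alpha/\varepsilon)=\log\sum e^{f_{i}}$ and $p_{i}=e^{f_{i}-f}$. Then
\[
\D f=\sum p_{i}(\D f_{i}-\log p_{i}),\qquad s^{2}f''=\sum p_{i}s^{2}f_{i}''+\Var_{p}(\log p_{i}-\D f_{i}),
\]
so $f$ is tame. The function $\log(\alpha/(1-e^{-\alpha}))$ is $O(\log(2+W))$, and $\log\varepsilon=-A+O(1)$. Both have bounded first and second derivatives in $\log s$. As $R\lesssim w^{1/8}$, this proves \eqref{eq:claimZ}.

It remains to bound the variance of $(|\I|-1)A$. If the run is long and $\ell(\gamma)\leq1$, then $|\I|=n$ outside an event of probability $\lesssim e^{-A}$, by Lemma \ref{lm:cusp}. Otherwise $A\lesssim1$. In both cases the variance is bounded.
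\end{proof}

\subsection{Decay of correlations}
For a positive matrix $N$, let
\[
\Delta(N)=\max\log\frac{N_{ab}N_{a'b'}}{N_{ab'}N_{a'b}}
\]
be its Birkhoff diameter, and let $\Delta=\infty$ for other nonnegative matrices. Multiplication by an invertible nonnegative matrix does not increase $\Delta$. Let $\Delta_{ij}$ be the diameter of the product over the runs strictly between the $i$-th and the $j$-th. The joint law of the states at the two ends of this product has density between $e^{-\Delta_{ij}}$ and $e^{\Delta_{ij}}$ with respect to the product law. Hence, if $X_{j}$ depends only on the term chosen in the $j$-th run and has variance $\sigma_{j}^{2}$, then
\[
|\Cov(X_{i},X_{j})|\lesssim\min(1,\Delta_{ij})\,\sigma_{i}\sigma_{j}.
\]
Adding a coboundary to $sF_{j}'$ does not change the sum of the covariances. So whenever $X_{j}-sF_{j}'$ is a coboundary, \eqref{eq:perron} gives
\begin{equation}\label{eq:second}
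s^{2}|\omega''|\lesssim\sum_{j}\big(\E|s^{2}F_{j}''|+\sigma_{j}^{2}D_{j}\big),\qquad D_{j}=\sum_{i\in\mathbb Z}\min(1,\Delta_{ij}).
\end{equation}
We have no pointwise bound on $D_{j}$, but the two currents $\mu$ and $m$ give a bound on average.

\begin{lemma}\label{lm:decay}
We have $\big\langle\sum_{j}D_{j}^{2}\big\rangle\lesssim1$.
\end{lemma}
\begin{proof}
For $i\leq j$, consider the product from the leaf preceding $e_{i}$ to the leaf following $e_{j}$. Up to reversing the bases it is totally nonnegative, so its diameter is attained at its four corner entries. These compute a cross ratio of the box $I_{i}\times J_{j}$, and the diameter is thus at most $2\mu(I_{i}\times J_{j})$. The same computation shows that a turning box in $Y$ has $\mu\lesssim K_{Y}$. By symmetry between past and future, and by the Cauchy--Schwarz inequality, it suffices to bound
\begin{equation}\label{eq:sumr}
\sum_{r\geq0}(1+r)^{2}\Big\langle\sum_{j}\min\big(1,\mu(I_{j}\times J_{j+r})\big)\Big\rangle .
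\end{equation}
The sum over $r$ can be taken outside the average because, for a fixed representation, its terms decay exponentially by Birkhoff's contraction theorem.

Fix a turning box $I\times J$ in $Y$. The possible continuations by $r$ runs define boxes $I\times J'$ with disjoint interiors. We claim that $m(I\times J')\lesssim e^{-cr}$. Among the $r+1$ turning boxes of the continuation, $q\gtrsim r$ are translates of one another, say in $Y_{1}$. Let $g$ map the first of them, $I_{1}\times J_{1}$, to the last. Then $I\times J'\subset I_{1}\times gJ_{1}$. Proposition \ref{prop:lower} gives $\varphi(g)\gtrsim(q-1)K_{Y_{1}}$ and $m(I_{1}\times J_{1})\lesssim1$. Counting the geodesics in $Y_{1}$ whose runs have bounded length gives $hK_{Y_{1}}\gtrsim1$. The claim now follows from Lemma \ref{lm:gibbs}.

We also know that $\sum_{J'}\mu(I\times J')\lesssim K_{Y}$ and, by Proposition \ref{prop:lower}, that $m(I\times J)\lesssim1/K_{Y}$. The contribution of $I\times J$ to \eqref{eq:sumr} is therefore at most a constant times
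\[
\sum_{r\geq0}(1+r)^{2}\min(K_{Y}^{-1},K_{Y}e^{-cr})\lesssim\frac{(1+\log K_{Y})^{3}}{K_{Y}}\lesssim1 .\qedhere
\]
\end{proof}

We now introduce two parameters. They are the size of the smallest pair of pants and the largest depth of a collar relative to an adjacent pair of pants:
\[
K(s)=\min_{Y}K_{Y},\qquad r(s)=\max_{Y}\max_{\gamma\subset\partial Y}\frac{\log(1+1/(sL_{\gamma}))}{K_{Y}} .
\]

\begin{prop}\label{prop:variation}
For all $s\in(0,1]$,
\[
s|u'|\lesssim u,\qquad\Big|1-\frac{su'}{u}\Big|\lesssim r+K^{-3/4},\qquad s^{2}\av{\varphi''}\lesssim K^{-1/4}.
\]
\end{prop}
\begin{proof}
There are boundedly many transitions from each state, so $\E(\log\pi_{j})^{2}\lesssim1$. By \eqref{eq:perron} and Lemma \ref{lm:terms}, $|\D\varphi|\lesssim\sum(A_{j}+\mathcal E_{j})$. Moreover, $A_{j}\lesssim rw_{j}$ and $\mathcal E_{j}\lesssim K^{-3/4}w_{j}$. The first two estimates follow from Proposition \ref{prop:lower} and \eqref{eq:speed}.

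For the third, we apply \eqref{eq:second} to
\begin{equation}\label{eq:X}
X_{j}=sF_{j}'+\log y_{j+1}(b)-\log y_{j}(a)=\log\pi_{j}-\D F_{j}.
\end{equation}
By Lemma \ref{lm:terms}, $\sigma_{j}^{4}\lesssim w_{j}^{1/2}\leq K^{-1/2}w_{j}$. We conclude by the Cauchy--Schwarz inequality and Lemma \ref{lm:decay}.
\end{proof}

\section{Entropy along rays}

When $r$ is small and $K$ is large, Proposition \ref{prop:variation} says that the entropy is almost proportional to $1/s$. We now show that in the other regimes it is almost constant.

\subsection{Deep collars}

\begin{lemma}\label{lm:cuspentropy}
We have $|H-1|\lesssim1/r+K^{-1/2}$.
\end{lemma}
\begin{proof}
We may assume that $r$ and $K$ are large. Let $\gamma\subset\partial Y$ realize $r$, and put $A=\log(1/\ell(\gamma))$. Consider the closed geodesics in $Y$ that alternate an excursion at $\gamma$ with $1\leq k\leq e^{A}$ and a fixed run across two triangles. There are at least $e^{p(A-C)}/p$ of them with $2p$ runs. By \eqref{eq:term}, each has $\varphi\leq p((n-1)A+CK_{Y})$. Hence $H\geq1-C/r$.

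For the upper bound, let $\vartheta=K^{-1/2}$. Lemma \ref{lm:surgery} and Proposition \ref{prop:lower} give
\[
\frac{1+2\vartheta}{n-1}\,\varphi(\eta)\geq\sum_{j}\big((1+\vartheta)A_{j}+c\vartheta w_{j}-C\big).
\]
Summing over all possible runs, that is, over $k$ and boundedly many choices, we find
\[
\sum e^{-(1+\vartheta)A-c\vartheta w+C}\lesssim\vartheta^{-1}e^{-c\vartheta K}.
\]
For large $K$ the left-hand side is less than $1$. The series $\sum_{\eta}e^{-(1+2\vartheta)\varphi(\eta)/(n-1)}$ then converges, so $H\leq1+2\vartheta$.
\end{proof}

\subsection{Small pairs of pants}
We call $Y$ \emph{small} if $s|x_{Y}|\leq1$ and \emph{large} otherwise. We put
\[
\theta(s)=\max_{Y}\min\big(s|x_{Y}|,\,1/(s|x_{Y}|)\big).
\]

\begin{lemma}\label{lm:jarnik}
If a pair of pants has coordinates of norm $\lesssim\theta$, then its closed geodesics have growth rate at least $(2-C\theta^{1/2})/(n-1)$.
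\end{lemma}
\begin{proof}
Consider the geodesics whose runs cross at most $N=\theta^{-1/2}$ triangles. Their lengths differ from those at $x_{Y}=0$ by $O(\theta N|\eta|)$, hence by a factor $1+O(\theta^{1/2})$. At $x_{Y}=0$, the function $\varphi$ is $(n-1)/2$ times the length in the thrice-punctured sphere, and the numbers of triangles in the runs are partial quotients. The hyperbolic growth rate of our geodesics is thus the Hausdorff dimension of the set of continued fractions with partial quotients at most $N$. By Jarn\'ik's theorem (\cite{Jar}), this is at least $1-C/N$.
\end{proof}

\begin{prop}\label{prop:small}
Suppose that some pair of pants is small and that $\theta$ is smaller than a suitable constant. Then $|H-2|\lesssim\theta^{c}$ and $s^{2}\av{\varphi''}\lesssim\theta^{c}$. If all pants are small, then also $s|u'|/u\lesssim\theta^{c}$.
\end{prop}
\begin{proof}
The first claim follows from Lemma \ref{lm:jarnik} and $H\leq2$. We use it to show that deep runs are rare. Apply Lemma \ref{lm:surgery} to $\rho_{s}$, taking for $\mathcal C$ the boundary curves of the small pants, with $\beta=\theta^{1/4}$ and $k_{0}=\theta^{-1/8}$. The curves of $\mathcal C$ have $\ell(\gamma)\lesssim\theta$. Let $h'$ be slightly larger than $2/(n-1)$. Summing over the values of $k$ for which a run is deep, we get
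\[
\sum_{k}e^{-h'(0.9\Psi-\hat\Psi-C)}\lesssim
\begin{cases}
k_{0}^{-0.8}+\ell(\gamma)^{0.8}\lesssim\theta^{0.1}&\text{for excursions},\\
\ell(\gamma)^{0.8}\beta^{-2}\lesssim\theta^{0.3}&\text{for crossings}.
\end{cases}
\]
Let $\psi=\sum_{\mathrm{deep}}\Psi_{j}$ and $f=\varphi-\psi/10+C'\theta^{0.1}|\eta|$. When we sum over all $\eta$ with a given $\hat\eta$, each run contributes a factor of at most $1+C\theta^{0.1}$. For $C'$ large, it follows that
\[
\sum_{\eta}e^{-h'f(\eta)}\leq\sum_{\hat\eta}e^{-h'\varphi_{\hat\rho}(\hat\eta)}<\infty ,
\]
because $H(\hat\rho)\leq2$. Since $\av{|\eta|}\lesssim1$, Lemma \ref{lm:count} yields
\begin{equation}\label{eq:rare}
\av{\psi}\lesssim(2-H)+\theta^{0.1}\lesssim\theta^{0.1}.
\end{equation}

We now modify \eqref{eq:X} by keeping the term $\log y_{j}$ only when $e_{j}$ lies in a large pair of pants. If $e_{j}$ lies in a small one, \eqref{eq:dominate} shows that the state $a$ has probability $\lesssim y_{j}(a)/y_{j}(1)\lesssim1$. Hence $\log y_{j}(a)$ has bounded variance, and the bound $\sigma_{j}^{4}\lesssim w_{j}^{1/2}$ still holds. There are three kinds of runs.
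\begin{enumerate}[i)]
\item If the run meets a large pair of pants, then $K_{j}\geq1/\theta$, and so $\mathcal E_{j}+\sigma_{j}^{4}\lesssim\theta^{1/2}w_{j}$.
\item If it is deep and meets only small pants, then $\mathcal E_{j}+\sigma_{j}^{4}\lesssim w_{j}\lesssim\Psi_{j}$, by the last step in the proof of Proposition \ref{prop:lower}.
\item Otherwise it is an excursion with $k<k_{0}$ in a small pair of pants. Then $X_{j}=sF_{j}'$, and \eqref{eq:xder} gives $s|F_{j}'|+s^{2}|F_{j}''|\lesssim k_{0}\theta$.
\end{enumerate}
By \eqref{eq:rare} and Proposition \ref{prop:lower}, the average of $\sum_{j}(\E|s^{2}F_{j}''|+\sigma_{j}^{4})$ is $\lesssim\theta^{0.1}$. The second claim follows from \eqref{eq:second} and Lemma \ref{lm:decay}.

If all pants are small, only ii) and iii) occur. In case ii) we have $\E|sF_{j}'|\leq\E|F_{j}|+\E|\D F_{j}|\lesssim w_{j}+A_{j}\lesssim\Psi_{j}$. This gives the last claim.
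\end{proof}

\subsection{The length of the ray}
Hyperbolic metrics in which all curves of $P$ are pinched converge to a single point of the Weil--Petersson completion (\cite{Mas}). They therefore converge to a point $N_{P}$ of the pressure completion of $\Hit$.

\begin{prop}\label{prop:ray}
If $P$ is adapted to $\rho$, the ray has length $\lesssim1$. If moreover all $|x_{Y}|\leq\theta_{0}$ with $\theta_{0}$ small, then $\dist(\rho,N_{P})\lesssim\theta_{0}^{c}$, whatever the value of $d$.
\end{prop}
\begin{proof}
Cut $(0,1]$ into dyadic intervals. By Proposition \ref{prop:variation} and Lemma \ref{lm:interval}, each of them has length $\lesssim1$. We can thus ignore boundedly many. We ignore the first one, and those near the value of $s$ at which the first pair of pants becomes small. Note that $K$, $r$ and $\theta$ change by a bounded factor when $s$ is halved.\\

\underline{\textit{First case: all pants are large.}} We apply Lemma \ref{lm:interval}, using Proposition \ref{prop:variation} when $r\leq1$, and also Lemma \ref{lm:cuspentropy} when $r\geq1$. The length of an interval is at most a constant times
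\[
K^{-1/8}+\min(r,1/r)^{1/2}.
\]
In this range $K_{Y}(s/2)\leq\frac34K_{Y}(s)$ for every $Y$. Hence $K\geq1$ decreases geometrically and $r$ increases geometrically, and the sum is bounded.\\

\underline{\textit{Second case: some pair of pants is small.}} The sum of $\theta(s)^{c}$ over dyadic values of $s$ is bounded. In particular, Proposition \ref{prop:small} applies outside boundedly many intervals. Together with Lemma \ref{lm:interval} ii), it bounds the length of each remaining interval by a constant times a power of $\theta$.\\

If all $|x_{Y}|\leq\theta_{0}$, then $\theta(s)\leq s\theta_{0}$. The last claim of Proposition \ref{prop:small} lets us use Lemma \ref{lm:interval} i) on every interval, including the first. The total length is then $\lesssim\theta_{0}^{c}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmC} and \ref{thmA}]
Theorem \ref{thmC} follows from Lemma \ref{lm:adapted} and Proposition \ref{prop:ray}. The ray reaches the Fuchsian locus, and the points $N_{P}$ form finitely many orbits under the mapping class group. This proves Theorem \ref{thmA}.
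\end{proof}

\section{Finiteness of the diameter}

It remains to compare the points $N_{P}$ for different $P$. We combine the grafting shortcut of \cite{BHMM} with the second part of Proposition \ref{prop:ray}, which allows arbitrary grafting at almost no cost.

\begin{prop}\label{prop:move}
Suppose that $S$ has genus at least $3$. If $P$ and $P'$ differ by an elementary move, then $N_{P}=N_{P'}$.
\end{prop}
\begin{proof}
The move replaces $\gamma$ by $\gamma'$ inside a one-holed torus or a four-holed sphere $\Sigma$. Let $P_{0}=P\cap P'$. At least two pairs of pants lie outside $\Sigma$. We can therefore choose one of them, $Y$, and a boundary curve $\beta$ of $\Sigma$ that is not adjacent to $Y$.\\

\underline{\textit{Step 1: a path of hyperbolic metrics.}} Fix a small $\theta_{0}$. Give length $\zeta$ to the boundary curves of $Y$ and length $\theta_{0}$ to the other curves of $P_{0}$. For $\zeta=0$, choose a smooth path of Fenchel--Nielsen coordinates for $\gamma$, starting where $\gamma$ has length $\theta_{0}$ and ending where $\gamma'$ has length $\theta_{0}$. For small $\zeta>0$, the same coordinates define hyperbolic metrics $S_{t}$, $t\in[0,1]$. The curves of $P$ in $S_{0}$, and those of $P'$ in $S_{1}$, have length at most $2\theta_{0}$.

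We claim that the critical exponent of $\Sigma\subset S_{t}$ stays away from $1$, uniformly in $t$ and $\zeta$. Attach funnels to $\Sigma$. A compact domain $\Omega$ in the resulting surface satisfies
\[
\mathrm{Area}(\Omega)\leq\mathrm{Length}(\partial\Omega)+\mathrm{Area}(\Omega^{*}),
\]
where $\Omega^{*}\subset\Sigma$ is the possibly empty subsurface with geodesic boundary obtained by tightening $\Omega$. Its area is at most $4\pi$. If it is nonempty, its boundary contains $\beta$ or an interior geodesic of $\Sigma$, so $\mathrm{Length}(\partial\Omega)$ is bounded below independently of $t$ and $\zeta$. The Cheeger constant, and hence the bottom of the spectrum, is therefore bounded below. The latter equals $\delta(1-\delta)$ when the critical exponent $\delta$ exceeds $1/2$ (\cite{Sul}), which proves the claim.

By Lemma \ref{lm:jarnik}, the critical exponent of $Y$ tends to $1$ as $\zeta\to0$. Let $\delta_{*}$ be the largest critical exponent of the pants outside $\Sigma$; it does not depend on $t$. We fix $\zeta$ so that $\delta_{*}$ exceeds the exponent of $\Sigma$ for all $t$.\\

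\underline{\textit{Step 2: grafting.}} Since $n\geq3$, there is a vector $z\in\R^{n}$ of sum zero that is not proportional to the vector $\lambda$ of a Fuchsian representation. Let $\rho_{t,R}$ be obtained from $S_{t}$ by adding $Rz$ to the coordinate $d$ of every curve of $P_{0}$. This does not change the representation on any component of $S\setminus P_{0}$, up to conjugation. Proposition \ref{prop:ray} gives
\begin{equation}\label{eq:ends}
\dist(\rho_{0,R},N_{P})+\dist(\rho_{1,R},N_{P'})\lesssim\theta_{0}^{c}.
\end{equation}
It thus suffices to prove that the length of $t\mapsto\rho_{t,R}$ tends to $0$ as $R\to\infty$. From now on, constants may depend on the path $S_{t}$, but not on $R$. We use the runs defined by $P$. Let $\psi(\eta)$ be the sum of $1+|k|$ over the runs that meet $\Sigma$ or cross $P_{0}$.\\

\underline{\textit{Step 3: $\av{\psi}\to0$ uniformly in $t$.}} Remove from $\eta$ the runs that cross $P_{0}$. Each remaining stretch joins two turning leaves in one component of $S\setminus P_{0}$. Let $N$ be its matrix. Let $|N|$ be the hyperbolic distance between equivariantly chosen base points on the two leaves. The first and last triangle matrices give $N_{11}\gtrsim\|N\|$, so $\log N_{11}\geq\frac{n-1}{2}|N|-C$.

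A stretch contributes $O(1+|N|)$ to $\psi$. This is seen by closing it up and applying the collar lemma, Lemma \ref{lm:crossing} and \eqref{eq:corner}. By the choice of $z$ and \eqref{eq:corner}, a crossing of $P_{0}$ has $\log M_{1n}\geq c(R+|k|)-C$. Finally, $\omega(\eta)$ is at least the sum of all these $\log N_{11}$ and $\log M_{1n}$.

Put $h_{*}=2\delta_{*}/(n-1)$, so that $h(\rho_{t,R})\geq h_{*}$. By Step 1, there is a small $\epsilon>0$ such that, for every $h'>h_{*}$, the sum of $\exp(-h'(\log N_{11}-\epsilon\psi))$ over all stretches is bounded uniformly in $t$. Indeed, this sum is dominated by convergent Poincar\'e series of the components. The corresponding sum over the crossings of $P_{0}$ tends to $0$ as $R\to\infty$. Hence $\sum_{\eta}e^{-h'(\varphi-\epsilon\psi)}$ converges for large $R$. Lemma \ref{lm:count} then gives $\epsilon\av{\psi}\leq1-h_{*}/h'$, which can be made arbitrarily small.\\

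\underline{\textit{Step 4: the length of the path.}} We apply \eqref{eq:perron} with derivatives in $t$. On the runs counted by $\psi$ we have $|F'|+|F''|\lesssim1+|k|$, and on the others $F$ is constant. Moreover, $\Var(F')\lesssim1$. Indeed, $\lambda$ varies only for the curve $\gamma$, and in a run at $\gamma$ the terms whose index does not maximize $\kappa$ have probability $\lesssim e^{-c|k|}$.

The coordinates $x$ are bounded, so $D_{j}\lesssim1$ by Birkhoff's contraction theorem. As in \eqref{eq:second}, it follows that $|\varphi'|+|\varphi''|\lesssim\psi$. By Step 3, both $u'$ and $\av{\varphi''}$ tend to $0$ uniformly, while $u\asymp1$. By \eqref{eq:speed},
\[
\int_{0}^{1}u\,\|\rho'\|^{2}dt=\int_{0}^{1}u\av{\varphi''}dt-u'(1)+u'(0)\longrightarrow0 .
\]
Together with \eqref{eq:ends}, this gives $\dist(N_{P},N_{P'})\lesssim\theta_{0}^{c}$, with a constant depending only on $S$ and $n$. Since $\theta_{0}$ is arbitrary, the two points coincide.
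\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Any two pants decompositions are related by finitely many elementary moves (\cite{HT}). By Proposition \ref{prop:move}, all the points $N_{P}$ coincide. By Theorem \ref{thmC}, every Hitchin representation lies within distance $C(S,n)$ of this point.
\end{proof}

\begin{thebibliography}{BHMM24}

\bibitem[ACR23]{ACR} T.~Aougab, M.~Clay, and Y.~Rieck. Thermodynamic metrics on outer space. \emph{Ergodic Theory Dynam. Systems}, 43(3):729--793, 2023.

\bibitem[BCLS15]{BCLS} M.~Bridgeman, R.~Canary, F.~Labourie, and A.~Sambarino. The pressure metric for Anosov representations. \emph{Geom. Funct. Anal.}, 25(4):1089--1179, 2015.

\bibitem[BCS18]{BCS} M.~Bridgeman, R.~Canary, and A.~Sambarino. An introduction to pressure metrics for higher Teichm\"uller spaces. \emph{Ergodic Theory Dynam. Systems}, 38, 2018. arXiv:1507.03894.

\bibitem[BD14]{BD} F.~Bonahon and G.~Dreyer. Parameterizing Hitchin components. \emph{Duke Math. J.}, 163(15):2935--2975, 2014.

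\bibitem[BHMM24]{BHMM} P.-L.~Blayac, U.~Hamenst\"adt, T.~Marty, and A.~E.~Monti. Hitchin grafting representations II: Dynamics. arXiv:2407.07748.

\bibitem[BIPP21]{BIPP} M.~Burger, A.~Iozzi, A.~Parreau, and M.~B.~Pozzetti. Currents, systoles, and compactifications of character varieties. \emph{Proc. Lond. Math. Soc.}, 123, 2021.

\bibitem[FG06]{FG} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 103:1--211, 2006.

\bibitem[HT80]{HT} A.~Hatcher and W.~Thurston. A presentation for the mapping class group of a closed orientable surface. \emph{Topology}, 19:221--237, 1980.

\bibitem[Jar29]{Jar} V.~Jarn\'ik. Zur metrischen Theorie der diophantischen Approximationen. \emph{Prace Mat.-Fiz.}, 36:91--106, 1928--29.

\bibitem[Lab06]{Lab} F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.}, 165(1):51--114, 2006.

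\bibitem[LZ17]{LZ} G.-S.~Lee and T.~Zhang. Collar lemma for Hitchin representations. \emph{Geom. Topol.}, 21:2243--2280, 2017.

\bibitem[Mas76]{Mas} H.~Masur. Extension of the Weil--Petersson metric to the boundary of Teichm\"uller space. \emph{Duke Math. J.}, 43:623--635, 1976.

\bibitem[MZ19]{MZ} G.~Martone and T.~Zhang. Positively ratioed representations. \emph{Comment. Math. Helv.}, 94:273--345, 2019.

\bibitem[OT23]{OT} C.~Ouyang and A.~Tamburelli. Length spectrum compactification of the $\mathrm{SO}_{0}(2,3)$-Hitchin component. \emph{Adv. Math.}, 420:108997, 2023.

\bibitem[PS17]{PS} R.~Potrie and A.~Sambarino. Eigenvalues and entropy of a Hitchin representation. \emph{Invent. Math.}, 209:885--925, 2017.

\bibitem[Sam14]{Sam} A.~Sambarino. Quantitative properties of convex representations. \emph{Comment. Math. Helv.}, 89:443--488, 2014.

\bibitem[Sul87]{Sul} D.~Sullivan. Related aspects of positivity in Riemannian geometry. \emph{J. Differential Geom.}, 25:327--351, 1987.

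\bibitem[Zha15]{Zhang} T.~Zhang. Degeneration of Hitchin representations along internal sequences. \emph{Geom. Funct. Anal.}, 25:1588--1645, 2015.

\end{thebibliography}

\end{document}
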